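\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\def\R{{\mathbb{R}}}
\def\eps{\varepsilon}
\def\dth{\partial_\theta}

\begin{document}
\title[Surfaces of nonnegative Gau{\ss} curvature]{Smooth Surfaces of
prescribed nonnegative Gau{\ss} Curvature close to a Cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By perturbing a cone, we show that every smooth two-dimensional metric of
nonnegative curvature has smooth local isometric embeddings into $\R^3$,
and we construct smooth convex surfaces over exterior domains whose
prescribed Gau{\ss} curvature may have an arbitrary zero set.
\end{abstract}

\maketitle

\section{Introduction}
Convex hypersurfaces of prescribed Gau{\ss} curvature are well understood
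as long as the curvature is positive. Guan~\cite{bg} solves the Dirichlet
problem on bounded domains under a subsolution condition, and Finster and
Schn\"urer~\cite{fs} find smooth solutions over exterior domains which stay
close to a cone. At zeros of the curvature the equation degenerates. In that
case $C^{1,1}$-solutions are obtained in~\cite{gtw}, solutions need not be
smooth~\cite{ds}, and the smoothness results of~\cite{pg,gs} restrict the
way in which the curvature vanishes. Such restrictions occur even in local
existence questions, the best known being the isometric embedding problem
(see~\cite{hh}). Lin~\cite{lin} proved that a smooth metric of nonnegative
curvature has local isometric embeddings into $\R^3$ of class $C^m$ for each
finite $m$, but his neighborhoods shrink as $m\to\infty$. Hong and
Zuily~\cite{hz} obtained $C^\infty$-solutions under further hypotheses on
the zeros, for instance if the curvature does not vanish to infinite order.
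To our knowledge, it has remained open whether nonnegativity alone is
enough.

Our main result is that it is.
\begin{theorem}\label{main}
Let $g$ be a $C^\infty$ Riemannian metric on a surface, with nonnegative
Gau{\ss} curvature near a point $p$. Then a neighborhood of $p$ has a
$C^\infty$ isometric embedding into $\R^3$.
\end{theorem}
Some regularity of the metric is needed here: a $C^{2,1}$-metric of
nonnegative curvature may have no local isometric embedding of class
$C^2$~\cite{ny}.

The proof comes from a degenerate version of the problem in~\cite{fs}. Let
$(r,\theta)$ be polar coordinates in $\R^2$, and consider
\begin{equation}\label{ext}
\left\{\begin{array}{rcll}
{\mathcal K}[u]\equiv\dfrac{\det D^2u}{(1+|Du|^2)^2}&=&f(x)
&\mbox{in }\R^2\setminus B_1,\\[.8em]
u&=&u_0+z\cdot x&\mbox{on }\partial B_1,
\end{array}\right.
\end{equation}
where $z\in\R^2$ is a parameter. We call $u$ {\em convex} if $D^2u\ge0$, and
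we call $f$ {\em smooth at infinity} if
\[ f=r^{-4}\,k(\theta,1/r)\qquad\mbox{with }k\in C^\infty(S^1\times[0,1]). \]
\begin{theorem}\label{thm2}
Let $h\in C^\infty(S^1)$ with $h''+h>0$. There is $\eps>0$ with the
following property. Suppose that $f\ge0$ is smooth at infinity,
$u_0\in C^\infty(S^1)$, and
\[ \|k\|_{C^{10}}+\|u_0-h\|_{C^{12}}\le\eps . \]
Then for almost every $z$ with $|z|<\eps$, problem~\eqref{ext} has a convex
solution of the form
\[ u=r\,w(\theta,1/r),\qquad w\in C^\infty(S^1\times[0,1]),\quad
w(\cdot,0)=h. \]
In particular, $u$ is smooth and $\sup|u-r\,h(\theta)|<\infty$. If the set
$\{f=0,\ D^2f\ne0\}$ contains no line segment, this holds for every $z$
with $|z|<\eps$.
\end{theorem}
Nothing is assumed about the zeros of $f$, whereas~\cite{fs} requires $f>0$
and a bound for $(|Df|+|D^2f|)/f$. For an exceptional $z$, the function $w$
which we construct can fail to be smooth, see Lemma~\ref{example}.

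By rescaling, we also solve the local problem of prescribed curvature.
\begin{theorem}\label{thm3}
Let $f\ge0$ be a $C^\infty$-function near a point $x_0\in\R^2$. Then
${\mathcal K}[u]=f$ has a convex $C^\infty$-solution in a neighborhood of
$x_0$.
\end{theorem}
The sign matters for statements of this kind, since smooth Monge--Amp\`ere
equations of degenerate hyperbolic or mixed type can be locally
unsolvable~\cite{kh}.

We now describe the proofs. All three theorems reduce to one Dirichlet
problem on the cylinder $S^1\times[0,1]$, for a function close to a cone.
The cylinder is a small geodesic annulus in Theorem~\ref{main}, and the
compactified exterior domain in Theorem~\ref{thm2}. The linearized operator
resembles $\partial_t^2+k\,\dth^2$, where $\partial_t$ stands for a vector
field $N$ which depends on the solution and approximates the rulings of the
cone. Differentiating $m$ times in $\theta$ produces a potential of size
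$m^2|D^2k|$. For a fixed $m$ it is absorbed by the smallness of $k$. This is
the energy method of~\cite{kn,lin}, and it gives solutions of finite
regularity. For large $m$ we show that the only obstruction is an arc of an
integral curve of $N$ on which $k=0$ and $D^2k\ne0$. The points with these
two properties lie on countably many curves, however complicated the zero
set of $k$ is. Moving the vertex of the cone turns $N$, and for almost every
position of the vertex no such arc is left.

Three ideas from the linear theory enter. A degeneracy is harmless if the
integral curves of $N$ keep meeting the elliptic region; this goes back to
Fedi\u{\i}~\cite{fe} and is used for quasilinear equations in~\cite{rsw}.
We choose for each $m$ a smooth vector field which almost commutes with $N$,
as in the method of Boas and Straube~\cite{bs}. The loss of regularity
along an exceptional arc is similar to that studied by Christ~\cite{ch}.

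\section{Preliminary a priori Estimates}
\begin{notation}
We write $\Omega=S^1\times[0,1]$, with coordinates $(\theta,t)$. Integrals
are taken over $\Omega$ with respect to $d\theta\,dt$. The norms of $L^2$
and of the Sobolev space $H^m$ are $\|\cdot\|$ and $\|\cdot\|_m$. Recall
that $H^{m+2}$ embeds compactly into $C^m$. The letter $c$ stands for
positive constants, not necessarily the same at each occurrence.
\end{notation}

Let $\nabla$ be a smooth torsion-free connection on $\Omega$ with
Christoffel symbols $\Gamma$, and let $B$ be a smooth symmetric $2$-tensor.
We put $A[u]=\nabla^2u+uB$ and always assume that $A_{tt}[u]=u_{tt}$ for all
$u$. For smooth functions $k\ge0$, $\Psi>0$ and $\varphi$ we study
\begin{equation}\label{cyl}
\left\{\begin{array}{rcll}
A_{\theta\theta}A_{tt}-A_{\theta t}^2&=&k\,\Psi(\theta,t,u,Du)
&\mbox{in }\Omega,\\
u&=&\varphi&\mbox{on }\partial\Omega,
\end{array}\right.
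\end{equation}
where $A=A[u]$. The {\em Codazzi condition} holds if there is a linear
first order operator $C$ with smooth coefficients such that for all $u$,
\begin{equation}\label{cod}
(\nabla_{\partial_t}A[u])(\dth,\cdot)
-(\nabla_{\dth}A[u])(\partial_t,\cdot)=k\,C[u].
\end{equation}
A {\em model} consists of smooth data $\Gamma^*,B^*,\Psi^*$, with associated
operator $A^*$, and of smooth functions $u^*,\psi_1,\psi_2$ such that
everywhere in $\Omega$,
\begin{gather*}
A^*_{\theta\theta}[u^*]>0,\qquad A^*_{\theta t}[u^*]=u^*_{tt}=0,\\
(\psi_1)_{tt}=(\psi_2)_{tt}=0,\qquad
\nu:=\left(A^*_{\theta t}[\psi_1],A^*_{\theta t}[\psi_2]\right)\ne0 .
\end{gather*}
The functions $\Psi^*$ and $\Psi$ need only be defined and positive on a
fixed compact neighborhood of the $1$-jet of $u^*$. The data are
{\em $\eps$-close} to the model if
\[ \|\Gamma-\Gamma^*\|_{C^{10}}+\|B-B^*\|_{C^{10}}+\|\Psi-\Psi^*\|_{C^{10}}
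+\|k\|_{C^{10}}+\|\varphi-u^*\|_{C^{12}}\le\eps . \]
For $u$ near $u^*$ we define
\[ b=\frac{A_{\theta t}}{A_{\theta\theta}},\qquad
N=\partial_t-b\,\dth,\qquad a=\frac{k\Psi}{A_{\theta\theta}^2}. \]
Finally, we set
\[ Z=\{0<t<1,\ k=0,\ D^2k\ne0\}. \]
Sections 2--5 are devoted to the following result.

\begin{theorem}\label{general}
Fix a model, and let $\eps>0$ be sufficiently small. Suppose that the data
are $\eps$-close to the model and satisfy~\eqref{cod}. Then for $|z|<\eps$,
problem~\eqref{cyl} with boundary values $\varphi+z_1\psi_1+z_2\psi_2$ has a
solution $u_z$ with $\|u_z-u^*\|_8\le c\eps$, where $c$ depends only on the
model. It belongs to $C^\infty(\Omega)$ unless $Z$ contains an arc of an
integral curve of its vector field $N$. This happens only for $z$ in a set
of measure zero.
\end{theorem}

We write the equation as
\[ F[u]:=u_{tt}-\frac{A_{\theta t}^2+k\Psi}{A_{\theta\theta}}=0 . \]
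The linearization of $F$ at any function $u$ near $u^*$ is
\begin{equation}\label{lin}
L\phi=A[\phi](N,N)+a\,A_{\theta\theta}[\phi]
-\frac{k}{A_{\theta\theta}}\left(\Psi_u\phi+\Psi_{u_\theta}\phi_\theta
+\Psi_{u_t}\phi_t\right).
\end{equation}
It has the form
\begin{equation}\label{form}
\begin{aligned}
L&=N^2+a\,\dth^2+\beta\,\dth+\gamma N+d\\
&=\partial_t^2-2b\,\dth\partial_t+(b^2+a)\,\dth^2+\hat\beta\,\dth
+\gamma\,\partial_t+d,\qquad a\ge0,
\end{aligned}
\end{equation}
with $\hat\beta=\beta-Nb-\gamma b$. By Jensen's inequality, an average of
operators of this form has again this form.

In the rest of this section, $L$ is any operator~\eqref{form}. Let $L'$ and
$L''$ arise by differentiating the coefficients in the second line
of~\eqref{form} once and twice in $\theta$, and put
\[ P_m\phi=L\,\dth^m\phi+m\,L'\dth^{m-1}\phi+\binom m2L''\dth^{m-2}\phi . \]
Terms with a negative index are omitted.

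\begin{lemma}[energy estimate]\label{energy}
Let $m\ge0$. Assume that $|\gamma|,|d|\le\frac1{50}$ and
\[ \|b\|_{C^3}+\|a\|_{C^2}+\|\beta\|_{C^2}+\|\gamma\|_{C^2}+\|d\|_{C^2}
\le\Lambda. \]
There are $\eta,c>0$, depending only on $m$ and $\Lambda$, such that the
following holds if $\|b\|_{C^2}\le\eta$. For $\phi\in C^{m+2}(\Omega)$
vanishing on $\partial\Omega$, the function $V=\dth^m\phi$ satisfies
$\|V\|\le4\|NV\|$ and
\begin{equation}\label{E}
\int\left(|NV|^2+aV_\theta^2\right)\le c\left(\|P_m\phi\|^2
+\|\phi\|_{m-1}^2+\int\left(|a_{\theta\theta}|+|\beta_\theta|\right)V^2
\right).
\end{equation}
\end{lemma}
\begin{proof}
If $f_1f_2=0$ on $\partial\Omega$, then
\begin{equation}\label{ibp}
\int(Nf_1)f_2=\int f_1\,(b_\theta f_2-Nf_2).
\end{equation}
With $f_1=V^2$ and $f_2=t$ we get $\int(1-tb_\theta)V^2=-2\int tV\,NV$.
For $\eta\le\frac12$ this gives $\|V\|\le4\|NV\|$. Next,
\[ -\int V\,LV=\int\left(|NV|^2+aV_\theta^2\right)
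-\int(b_\theta+\gamma)V\,NV
-\int\left(\tfrac12a_{\theta\theta}-\tfrac12\beta_\theta+d\right)V^2 . \]
The terms with $\gamma$ and $d$ are together at most $\frac25\|NV\|^2$ in
absolute value. Let $U=\dth^{m-1}\phi$. Substituting $\partial_t=N+b\,\dth$,
we find
\begin{align*}
L'U&=-2b_\theta NV+a_\theta V_\theta+(\hat\beta_\theta+b\gamma_\theta)V
+\gamma_\theta NU+d_\theta U,\\
L''\dth^{m-2}\phi&=-2b_{\theta\theta}NU+(2b_\theta^2+a_{\theta\theta})V
+R,\qquad\|R\|\le c\|\phi\|_{m-1}.
\end{align*}
We multiply these expressions by $V$ and integrate. We have
$\int a_\theta VV_\theta=-\frac12\int a_{\theta\theta}V^2$ and
$|\hat\beta_\theta|\le|\beta_\theta|+c\eta$. By~\eqref{ibp}, the terms
containing $NU$ are bounded by $c\|U\|\,\|NV\|$. Hence the left side
of~\eqref{E} is at most
\[ \left(\tfrac25+c\eta\right)\|NV\|^2
+c\left(\|P_m\phi\|+\|\phi\|_{m-1}\right)\|NV\|
+c\int\left(|a_{\theta\theta}|+|\beta_\theta|\right)V^2 . \]
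For small $\eta$ the claim follows from Young's inequality.
\end{proof}

\begin{lemma}[normal derivatives]\label{normal}
Let $m\ge2$, and let $\phi\in C^{m+1}(\Omega)$ vanish on $\partial\Omega$.
Then
\[ \|\phi\|_m\le c\Big(\|\dth^m\phi\|
+\sum_{|\alpha|=m-2}\|L\,\partial^\alpha\phi\|+\|\phi\|_{m-1}\Big), \]
where $c$ depends on $m$ and the supremum of the coefficients of $L$.
\end{lemma}
\begin{proof}
Let $y_j=\|\partial_t^j\dth^{m-j}\phi\|$, and let $Y$ be the expression in
brackets. The second line of~\eqref{form} gives
$y_j\le c(y_{j-1}+y_{j-2}+Y)$ for $2\le j\le m$. Integration by parts gives
$y_1^2\le y_0y_2$. Thus $y_1\le cY$, and inductively $y_j\le cY$ for all
$j$.
\end{proof}

\begin{lemma}\label{small}
There are absolute constants $\eta_0,c>0$ such that the following holds if
the coefficients of $L-\partial_t^2$ have $C^4$-norm at most $\eta_0$. For
$\phi\in C^6(\Omega)$ vanishing on $\partial\Omega$,
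\[ \|\phi\|\le c\|L\phi\|,\qquad\|\phi\|_4\le c\|L\phi\|_4 . \]
If $\phi$ is smooth, then also
$\|\dth^8\phi\|\le c(\|P_8\phi\|+\|\phi\|_7)$.
\end{lemma}
\begin{proof}
For $m\le8$ and small $\eta_0$, Lemma~\ref{energy} applies and the last term
in~\eqref{E} can be absorbed. So
$\|\dth^m\phi\|\le c(\|P_m\phi\|+\|\phi\|_{m-1})$, which gives the first and
the last claim. The Leibniz rule and Lemma~\ref{normal} now yield
$\|\phi\|_4\le c(\|L\phi\|_4+\|\phi\|_3)$. We remove $\|\phi\|_3$ by
interpolating between $\|\phi\|_4$ and $\|\phi\|$.
\end{proof}

\section{$H^8$-Estimates}
We put $v=u-\varphi$ and $J^2v=(v,Dv,D^2v)$. Then $v$ vanishes on
$\partial\Omega$, and the equation reads $\Phi(\theta,t,J^2v)=0$ with a
smooth function $\Phi$.

\begin{lemma}\label{diff}
Let $v$ be a smooth solution of $\Phi(\theta,t,J^2v)=0$, let $L$ be the
linearization at $v$, and let $m\ge8$. Then
\[ \|P_mv\|+\sum_{|\alpha|=m-2}\|L\,\partial^\alpha v\|
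\le c\left(\|\Phi(\cdot,\cdot,0)\|_{C^m}+\|v\|_{m-1}\right), \]
where $c$ depends on $m$ and on bounds for $\|\Phi\|_{C^{m+1}}$ and
$\|v\|_{C^{\lfloor m/2\rfloor+2}}$.
\end{lemma}
\begin{proof}
Let $X=(\theta,t,J^2v)$. By Fa\`a di Bruno's formula, $\dth^m(\Phi(X))$ is a
sum over the partitions of $m$ objects, in which a block of size $j$
contributes a factor $\dth^jX$. For $i=0,1,2$, the partitions with a block
of size $m-i$ add up to
\[ \binom mi\,\dth^i\big(D\Phi(X)\big)\cdot\dth^{m-i}X . \]
No partition is counted twice because $m-2>m/2$. The sum of these three
expressions is $P_mv$.

We expand the remaining terms into components. One of them is the explicit
derivative $(\dth^m\Phi)(X)$, which is bounded by
$\|\Phi(\cdot,\cdot,0)\|_{C^m}+c|J^2v|$. Each of the others is a bounded
function times a nonempty product of components of $J^2\dth^jv$ with
$1\le j\le m-3$. At most one factor has $j>m/2$. We estimate a factor of
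highest order in $L^2$ and all others in $L^\infty$, and obtain the bound
$c\|v\|_{m-1}$. This proves the estimate for $P_mv$.

Likewise, $\partial^\alpha(\Phi(X))$ with $|\alpha|=m-2$ is the sum of
$L\,\partial^\alpha v$ and of terms with at most $m-3$ derivatives on each
factor $J^2v$. These are estimated in the same way.
\end{proof}

For two functions $u,\tilde u$ near $u^*$ we have
$F[u]-F[\tilde u]=\bar L(u-\tilde u)$, where $\bar L$ is the average of the
linearizations along the segment from $\tilde u$ to $u$. By~\eqref{lin},
each coefficient of $L-\partial_t^2$ is a combination of $b$ and $k$, and
both vanish for the model. Therefore, if the data are $\eps$-close and
$u,\tilde u$ have $C^6$-distance at most $\sigma$ from $u^*$, then
\begin{equation}\label{coeff}
\mbox{the coefficients of $L-\partial_t^2$ and $\bar L-\partial_t^2$ are at
most $c(\sigma+\eps)$ in $C^4$.}
\end{equation}

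\begin{lemma}\label{exist}
There are $\eps_1,c>0$, depending only on the model, such that for
sufficiently small $\eps$ and $\eps$-close data, problem~\eqref{cyl} has
exactly one solution with $\|u-\varphi\|_8\le\eps_1$. It satisfies
$\|u-\varphi\|_8\le c\eps$, and it is smooth if $k>0$ on $\Omega$.
\end{lemma}
\begin{proof}
By~\eqref{coeff} we can choose $\eps_1$ such that Lemma~\ref{small} applies
to $L$ and $\bar L$ whenever $\eps\le\eps_1$ and the functions involved have
$H^8$-distance at most $\eps_1$ from $\varphi$. Uniqueness follows at once.

Let $u=\varphi+v$ be a smooth solution with $\|v\|_8\le\eps_1$. Since
$\|F[\varphi]\|_{C^8}\le c\eps$ and $\bar Lv=-F[\varphi]$, we have
$\|v\|\le c\eps$. Lemmas~\ref{normal}, \ref{small} and~\ref{diff} give
$\|v\|_8\le c(\eps+\|v\|_7)$. By interpolation,
\begin{equation}\label{apriori}
\|v\|_8\le c\eps .
\end{equation}

Suppose that $k>0$. For $u^0=\varphi+\eps t(t-1)$ we have $A_{tt}\ge\eps$,
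$|A_{\theta t}|\le c\eps$ and $A_{\theta\theta}\ge1/c$. So $u^0$
solves~\eqref{cyl} with a function $k^0>0$ in place of $k$, and
$\|k^0\|_{C^{10}}\le c\eps$. Consider the set of $s\in[0,1]$ for which the
problem with $(1-s)k^0+sk$ has a smooth solution with $\|v\|_8\le\eps_1$. It
contains $0$. If $\eps$ is small, \eqref{apriori} improves the bound to
$\eps_1/2$. All these problems are elliptic, and their linearizations are
injective by Lemma~\ref{small}. The Fredholm alternative, the implicit
function theorem in $C^{8,\alpha}$ and Schauder theory~\cite{gt} show that
the set is open. It is closed, because a limit of solutions is a
$C^6$-solution of an elliptic equation and hence smooth up to the boundary.
Thus it contains $1$.

For general $k\ge0$, let $u^\delta$ be the solution for $k+\delta$, where
$0<\delta\le\eps$. By~\eqref{apriori}, a subsequence converges for
$\delta\to0$ in $C^6$, and weakly in $H^8$, to the required solution.
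\end{proof}

\section{Remaining A Priori Estimates}
We keep the smooth functions $u^\delta$ from the last proof and assume the
Codazzi condition. By uniqueness, $u^\delta\to u$ in $C^6$ as $\delta\to0$.
A superscript $\delta$ marks quantities formed with $u^\delta$ and
$k+\delta$. From now on, constants may depend on the data but not on
$\delta$. We put
\[ q=|k|+|Dk|+|D^2k| . \]

\begin{lemma}\label{structure}
The coefficients of $L^\delta$ satisfy
\[ a^\delta=(k+\delta)\,a_1,\qquad
\beta^\delta=k_\theta\,\beta_1+k\,\beta_2+\delta\,\beta_3 , \]
where $a_1\ge1/c$, and $a_1,\beta_1,\beta_2,\beta_3$ are bounded in $C^2$
uniformly in $\delta$.
\end{lemma}
\begin{proof}
We drop the superscript. The statement on $a$ is its definition. Let
$E=\dth$ and write $\nabla_NN=\mu E+\mu'N$. Since
\[ A[\phi](N,N)=N^2\phi-(\nabla_NN)\phi+B(N,N)\phi, \]
formula~\eqref{lin} shows that $\beta+\mu$ is $k+\delta$ times a function
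bounded in $C^2$. It remains to compute $\mu$.

For $A=A[u^\delta]$, the definition of $N$ and the equation give
\[ A(N,E)=0,\qquad A(N,N)=\omega:=\frac{(k+\delta)\Psi}{A_{\theta\theta}}. \]
Thus $A(N,\cdot)=\omega\,dt$. We differentiate the first identity along $N$
and the second along $E$,
\begin{align*}
0&=(\nabla_NA)(E,N)+\mu A_{\theta\theta}+\omega\,dt(\nabla_NE),\\
\omega_\theta&=(\nabla_EA)(N,N)+2\omega\,dt(\nabla_EN).
\end{align*}
By~\eqref{cod}, $(\nabla_NA)(E,N)-(\nabla_EA)(N,N)=k\,C[u^\delta](N)$. Hence
\[ \mu A_{\theta\theta}=-\omega_\theta
+\omega\,dt(2\nabla_EN-\nabla_NE)-k\,C[u^\delta](N). \]
This has the asserted form. The coefficients involve at most three
derivatives of $u^\delta$, which is bounded in $C^6$.
\end{proof}

The next lemma allows us to absorb any multiple of the potential $q$.

\begin{lemma}\label{absorb}
Assume that $Z$ contains no arc of an integral curve of $N$. For every
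$\tau>0$ there are $\kappa,c_\tau>0$ such that for all sufficiently small
$\delta$ and all $W\in C^1(\Omega)$,
\[ \int qW^2\le\tau\int\left(W^2+|N^\delta W|^2\right)
+c_\tau\int_{\{k\ge\kappa\}}W^2 . \]
\end{lemma}
\begin{proof}
Divide $[0,1]$ into closed intervals of equal length $\ell$, where
$8\ell^2\max q\le\tau$. By a {\em piece} we mean the part of an integral
curve of $N^\delta$ over one of these intervals, parametrized by $t$.

We claim that there is $\kappa>0$ such that for small $\delta$, every piece
which meets $\{q\ge\tau\}$ contains a point where $k\ge2\kappa$. Otherwise a
sequence of pieces with $\delta\to0$ converges to an arc of an integral
curve of $N$ which meets $\{q\ge\tau\}$ and on which $k=0$. On a subarc in
the interior of $\Omega$ we then have $q>0$. There $Dk=0$ because $k\ge0$.
So this subarc lies in $Z$, a contradiction.

As $k$ is Lipschitz, each such piece $J$ contains a subarc $J'$ on which
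$k\ge\kappa$ and whose length $\ell'>0$ does not depend on $J$ or $\delta$.
By the fundamental theorem of calculus,
\[ \int_JW^2\,dt\le\frac{2\ell}{\ell'}\int_{J'}W^2\,dt
+2\ell^2\int_J|N^\delta W|^2\,dt . \]
Since $|b^\delta_\theta|\le\frac12$, the Jacobian of the flow of $N^\delta$
lies between $\frac12$ and $2$. We sum over the pieces of each integral
curve and integrate over the initial points,
\[ \int_{\{q\ge\tau\}}W^2\le\frac{8\ell}{\ell'}\int_{\{k\ge\kappa\}}W^2
+8\ell^2\int|N^\delta W|^2 . \]
On the rest of $\Omega$ we have $q<\tau$, and the lemma follows.
\end{proof}

\begin{lemma}[higher derivatives]\label{smooth}
If $Z$ contains no arc of an integral curve of $N$, then
$u\in C^\infty(\Omega)$.
\end{lemma}
\begin{proof}
Let $v^\delta=u^\delta-\varphi$. We prove by induction that
$\|v^\delta\|_m$ stays bounded as $\delta\to0$. This is known for $m=8$. Let
$m\ge9$, and assume it for $m-1$.

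We first choose coordinates in which $b$ is small enough for
Lemma~\ref{energy}. The flow of $N$ is given by
\[ \chi_t=-b(\chi,t),\qquad\chi(\xi,0)=\xi . \]
Since $b\in C^4$, the function $\chi-\xi$ is of class $C^4$ and periodic in
$\xi$. Let $\tilde\chi-\xi$ be a smooth periodic $C^4$-approximation of it,
and define new coordinates $(\xi,t)$ by $\theta=\tilde\chi(\xi,t)$. In these
coordinates $L^\delta$ has again the form~\eqref{form}, with the same
$N^\delta,\gamma^\delta,d^\delta$ and with
\[ \tilde b=\frac{b^\delta+\tilde\chi_t}{\tilde\chi_\xi},\qquad
\tilde a=\frac{a^\delta}{\tilde\chi_\xi^2},\qquad
\tilde\beta=\frac{\beta^\delta}{\tilde\chi_\xi}
-\frac{a^\delta\tilde\chi_{\xi\xi}}{\tilde\chi_\xi^3}. \]
The bound $\Lambda$ in Lemma~\ref{energy} can be chosen independent of
$\delta$ and of the approximation. Moreover,
$|\gamma^\delta|,|d^\delta|\le\frac1{50}$ by~\eqref{coeff}, and
$\tilde b\to0$ in $C^2$ as $\tilde\chi\to\chi$ and $\delta\to0$. So we can
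fix $\tilde\chi$, depending on $m$, such that Lemma~\ref{energy} applies for
all small $\delta$. The change of coordinates is smooth and independent of
$\delta$, so the Sobolev norms are replaced by equivalent ones. We work in
the new coordinates from now on. By Lemma~\ref{structure},
\[ \tilde a\ge k/c,\qquad
|\tilde a_{\xi\xi}|+|\tilde\beta_\xi|\le c(q+\delta). \]

As $\lfloor m/2\rfloor+2\le m-3$, the induction hypothesis and
Lemma~\ref{diff} give
\begin{equation}\label{rem}
\|P_mv^\delta\|+\sum_{|\alpha|=m-2}\|L^\delta\partial^\alpha v^\delta\|
\le c .
\end{equation}
Let $U=\partial_\xi^{m-1}v^\delta$, $V=U_\xi$ and
${\mathcal E}=\int(|N^\delta V|^2+\tilde aV_\xi^2)$. Then $\|U\|\le c$ and
$\|V\|^2\le16\,{\mathcal E}$. Lemmas~\ref{energy} and~\ref{absorb} yield
\[ {\mathcal E}\le c+c\int(q+\delta)V^2
\le c+c(\tau+\delta)\,{\mathcal E}+c_\tau\int_{\{k\ge\kappa\}}V^2 , \]
where $c$ does not depend on $\tau$. We fix $\tau$ so that
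$c(\tau+\delta)\le\frac12$ for small $\delta$. Let $\zeta$ be a smooth
function which equals $1$ on $\{k\ge\kappa\}$ and vanishes on
$\{k\le\kappa/2\}$. On its support $\tilde a$ has a positive lower bound,
and therefore
\[ \int\zeta^2V^2=-\int U\,(\zeta^2V)_\xi\le c_\tau\sqrt{\mathcal E}. \]
Hence ${\mathcal E}\le c+c_\tau\sqrt{\mathcal E}$. So ${\mathcal E}$ and
$\|V\|$ are bounded as $\delta\to0$. By~\eqref{rem} and Lemma~\ref{normal},
the same holds for $\|v^\delta\|_m$.
\end{proof}

\section{Choice of the Boundary Values}
For $|z|<\eps$, the data with boundary values
$\varphi+z_1\psi_1+z_2\psi_2$ are $c\eps$-close to the model. Let $u_z$ be
the solution from Lemma~\ref{exist}, and let $b_z$, $N_z$ be the associated
quantities. Constants in this section depend only on the model.

\begin{lemma}\label{turn}
If $\eps$ is sufficiently small, then for every $p\in\Omega$ and
$\sigma\in\R$, the set $\{z:b_z(p)=\sigma\}$ is contained in a Lipschitz
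curve.
\end{lemma}
\begin{proof}
Let $z,z'$ belong to this set. Then $|\sigma|\le c\eps$, and
\begin{equation}\label{same}
(A_{\theta t}-\sigma A_{\theta\theta})[u_z-u_{z'}](p)=0 .
\end{equation}
Write $u_z-u_{z'}=\psi+\phi$ with
$\psi=(z_1-z_1')\psi_1+(z_2-z_2')\psi_2$. Then $\phi$ vanishes on
$\partial\Omega$, and $\bar L\phi=-\bar L\psi$. Since $\psi_{tt}=0$,
Lemma~\ref{small} and~\eqref{coeff} give
\[ \|\phi\|_{C^2}\le c\|\phi\|_4\le c\|\bar L\psi\|_4\le c\eps|z-z'| . \]
Inserting this into~\eqref{same}, we obtain for small $\eps$ that
\[ |\nu(p)\cdot(z-z')|\le c\eps|z-z'|\le\tfrac12|\nu(p)|\,|z-z'| . \]
Thus the set is a Lipschitz graph over a subset of the line $\nu(p)^\perp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
In view of Lemmas~\ref{exist} and~\ref{smooth}, only the last assertion
remains. At a point of $Z$, one of the functions $k_\theta$, $k_t$ has
nonzero gradient, and both vanish on $Z$. So near this point $Z$ is
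contained in a smooth embedded curve. We cover $Z$ by countably many open
sets $O_j$ such that $Z\cap O_j$ lies on a smooth embedded curve $S_j$, and
we choose a countable dense subset of each $S_j$.

Suppose that $Z$ contains an arc of an integral curve of $N_z$. A subarc is
then an open subset of some $S_j$. It contains one of the chosen points $p$,
and $N_z(p)$ is tangent to $S_j$. This prescribes the value of $b_z(p)$. By
Lemma~\ref{turn}, all such $z$ lie on countably many Lipschitz curves.
\end{proof}

\section{Geometric Constructions}
\begin{proof}[Proof of Theorem~\ref{main}]
Let $\rho>0$ be small, and choose a point $p'$ at distance $3\rho/2$ from
$p$. It suffices to embed the rescaled metric $\hat g=\rho^{-2}g$. In
geodesic polar coordinates about $p'$, with radius $1+t$, we have
\[ \hat g=dt^2+G^2d\theta^2\qquad\mbox{on }\Omega , \]
and $p$ lies on the circle $t=\frac12$. Let $k\ge0$ be the Gau{\ss}
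curvature of $\hat g$. As $\rho\to0$, we have $G\to1+t$ and $k\to0$ in
$C^\infty(\Omega)$.

Let $\nabla$ be the Levi-Civita connection of $\hat g$, and let $B=0$. Then
\[ A_{\theta\theta}=u_{\theta\theta}-\frac{G_\theta}{G}u_\theta+GG_tu_t,
\qquad A_{\theta t}=u_{\theta t}-\frac{G_t}{G}u_\theta,\qquad
A_{tt}=u_{tt}. \]
The curvature tensor of $\hat g$ is $k$ times a smooth tensor, so the Ricci
identity gives~\eqref{cod}. With $\Psi=G^2(1-u_t^2)-u_\theta^2$,
the equation in~\eqref{cyl} is the Darboux equation
\begin{equation}\label{darboux}
\det\nabla^2u=k\,\det\hat g\,\left(1-|\nabla u|^2\right).
\end{equation}
As the model we take the limit $G=1+t$ together with the cone
$u^*=(1+t)/2$ and with $\psi_1=\cos\theta$, $\psi_2=\sin\theta$. Indeed,
\[ A^*_{\theta\theta}[u^*]=\frac{1+t}2,\qquad
A^*_{\theta t}[u^*]=u^*_{tt}=0,\qquad
\nu=\frac{(\sin\theta,-\cos\theta)}{1+t}. \]
For small $\rho$, Theorem~\ref{general} with $\varphi=u^*$ provides a smooth
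solution of~\eqref{darboux} with $|\nabla u|<1$.

The Riemannian metric $\hat g-du^2$ has Gau{\ss} curvature
\[ \frac1{1-|\nabla u|^2}\left(k-\frac{\det\nabla^2u}
{\det\hat g\,(1-|\nabla u|^2)}\right)=0 , \]
see~\cite{hh}. So near $p$ there are smooth coordinates $X^1,X^2$ with
$\hat g-du^2=(dX^1)^2+(dX^2)^2$. The map $(X^1,X^2,u)$ is a smooth isometric
embedding of a neighborhood of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Put $t=1/r$ and $u=r\,w(\theta,t)$. A computation in polar coordinates shows
that $A[w]=t\,D^2u$ as bilinear forms, where
\[ A_{\theta\theta}=w_{\theta\theta}+w-tw_t,\qquad
A_{\theta t}=w_{\theta t},\qquad A_{tt}=w_{tt}. \]
Consequently $\det D^2u=t^4(A_{\theta\theta}A_{tt}-A_{\theta t}^2)$. The
equation ${\mathcal K}[u]=f$ thus becomes the equation in~\eqref{cyl} for
$w$, with
\[ \Psi=\left(1+(w-tw_t)^2+w_\theta^2\right)^2 . \]
Here $B=d\theta^2$, and the only nonzero Christoffel symbol is
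$\Gamma^t_{\theta\theta}=t$. The identities
\[ \partial_tA_{\theta\theta}=\dth A_{\theta t}-tA_{tt},\qquad
\partial_tA_{\theta t}=\dth A_{tt} \]
say that~\eqref{cod} holds with $C=0$. The model consists of these
$\Gamma,B,\Psi$, the function $h(\theta)$, and $\psi_1=t\cos\theta$,
$\psi_2=t\sin\theta$. We apply Theorem~\ref{general} with
$\varphi=(1-t)h+tu_0$. For almost every small $z$ it gives a smooth $w$ with
$w(\cdot,0)=h$ and $w=u_0+z\cdot x$ for $t=1$. Since $A_{\theta\theta}>0$
and $k\ge0$, the function $u$ is convex and $D^2u$ vanishes nowhere.

For the last assertion, suppose that $Z$ contains an arc of an integral
curve of $N$. Along it $A(N,\cdot)=0$. So $Du$ is constant on the
corresponding arc in $\R^2$, which lies in $\{f=0,\ D^2f\ne0\}$. By
convexity, $u$ is affine on the convex hull of a short subarc. This hull has
no interior points because $D^2u\ne0$. Hence the subarc is a line segment.
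\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $y_0=(3,0)$, and let $\zeta\ge0$ be smooth, supported in $B_1(y_0)$ and
equal to $1$ near $y_0$. For small $\rho$, the function
\[ f_\rho(y)=\rho^2\,\zeta(y)\,f(x_0+\rho(y-y_0)) \]
satisfies the hypotheses of Theorem~\ref{thm2} with $h=u_0=1$. Let
$\tilde u$ be one of the resulting smooth solutions. Then
$u(x)=\rho\,\tilde u(y_0+(x-x_0)/\rho)$ solves ${\mathcal K}[u]=f$ near
$x_0$.
\end{proof}

\begin{appendix}
\section{Notes}
We first show that the exceptional set in Theorem~\ref{general} can be
nonempty.

\begin{lemma}\label{example}
Consider the problem on $\Omega$ from the proof of Theorem~\ref{thm2}, with
$h=u_0=1$ and $z=0$. There are smooth functions $k\ge0$, arbitrarily small
in $C^{10}$, for which the solution $w$ of Lemma~\ref{exist} is not in
$C^\infty(\Omega)$.
\end{lemma}
\begin{proof}
For small $\lambda>0$ let
\[ p(t)=1+\lambda t(t-1),\qquad w^0=1+(p-1)(1-\cos\theta),\qquad
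\omega=\frac\lambda p-\frac{p'^2}{p^2}. \]
Then $\omega\ge\lambda/2$. For $w^0$ we have
$A_{tt}=2\lambda(1-\cos\theta)$ and
$A_{\theta t}^2\le2\lambda^2(1-\cos\theta)$. So $w^0$ solves the problem for
a function $k^0\ge0$ of size $O(\lambda)$. Let
$T_i=\partial_t^2+i(i+1)\omega$ on $[0,1]$, with Dirichlet conditions. For a
large even number $j$, take the smallest $\lambda>0$ for which $T_j$ is not
negative definite. Then $\lambda\le2\pi^2/j^2$, the operator $T_j$ has a
positive null function, and $T_i$ is injective for $i<j$. We set
$k=k^0+\mu(1-\cos\theta)^{j/2}$ with a small $\mu>0$.

Assume that $w$ is smooth. By uniqueness it is even in $\theta$. The Taylor
coefficients $\phi_i(t)$ of $\phi=w-w^0$ at $\theta=0$ vanish for $t=0,1$,
and
\[ \bar L\phi=(k-k^0)\,\Psi/A_{\theta\theta}, \]
where the right side is evaluated at $w^0$. In $\bar L-\partial_t^2$ the
coefficient of $\dth\partial_t$ is $O(\theta)$, and all other coefficients
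are $O(\theta^2)$. Once the Taylor coefficients below order $i$ vanish, the
terms of order $\theta^i$ therefore give an ordinary differential equation
for $\phi_i$. For $i=0,2$ it is homogeneous and close to $\phi_i''=0$, so
$\phi_0=\phi_2=0$. For even $i\ge4$ its left side is then
\[ \phi_i''-2i\,\frac{p'}p\,\phi_i'+i(i-1)\frac\lambda p\,\phi_i
=p^i\,T_i(p^{-i}\phi_i). \]
Hence $\phi_i=0$ for $i<j$, and $T_j(p^{-j}\phi_j)>0$. Integrating against
the positive null function of $T_j$ gives a contradiction.
\end{proof}

The smallness assumption in Theorem~\ref{thm2} is no restriction for the
end of the surface. If $f\ge0$ is smooth at infinity, then $R^2f(Rx)$
corresponds to $R^{-2}k(\theta,t/R)$, which is small for large $R$. So $f$
is the Gau{\ss} curvature of a smooth convex graph over $\R^2\setminus B_R$
which is close to the cone $r\,h(\theta)$. On the other hand, our
assumptions on $f$ at infinity are stronger than those in~\cite{fs}, and
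Theorem~\ref{thm2} does not contain the results of that paper.

Finally, two dimensions are essential for our choice of the boundary values.
In higher dimensions the set $Z$ lies on countably many hypersurfaces rather
than curves. An arc in $Z$ then need not pass through one of countably many
points fixed in advance, and the proof of Theorem~\ref{general} breaks down.
We do not know whether Theorem~\ref{thm3} holds for hypersurfaces of
dimension at least three.
\end{appendix}

\end{document}
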